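\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ci}{\mathbb C_\infty}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bO}{\mathbf O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
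\newcommand{\hR}{\widehat{\mathcal R}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}

\title[Multiple zeta values and mixed Tate motives]{Multiple zeta values and mixed Tate motives on curves of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brown proved that multiple zeta values account for all periods of mixed Tate motives over $\mathbb Z$. We prove a function field counterpart for every curve over $\Fq$ with a rational point at infinity and for every conductor $\ff$. A fixed $p$-power of each period of an unramified mixed Tate motive over the narrow ray class field of conductor $\ff$ is a combination of multiple zeta values of level $\ff$ and powers of the Tate period. Conversely, all these zeta values come from such motives. In particular, whatever the class number, Thakur's sums over principal ideals generate up to Frobenius all the unramified mixed Tate periods of the Hilbert class field, including Goss's zeta values.
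\end{abstract}

\subjclass[2020]{Primary 11M38; Secondary 11G09, 11J93, 11M32}
\keywords{Multiple zeta values, Goss's zeta values, Drinfeld modules, $A$-motives, periods}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Background}
Let $A$ be the ring of functions on a curve over $\Fq$ which are regular away from a rational point. Chang and Yu \cite{CY07} found the algebraic relations among the zeta values of $A=\Fq[\theta]$. Green and Ngo Dac \cite{GN20} did so for elliptic curves, and proposed to go on to arbitrary curves. Both works treat zeta values as periods of extensions of Tate objects. This raises a more basic question: which motives arise from zeta values, and are all the possible ones obtained?

Over $\mathbb Q$ the answer involves multiple zeta values. By Brown's theorem \cite{Bro12}, they span the periods of mixed Tate motives over $\mathbb Z$ up to powers of $2\pi i$. Deligne \cite{Del10} proved similar statements for a few cyclotomic levels, such as $2,3,4$ and $8$. Goncharov \cite{Gon01} showed that the motivic statement fails at every prime level $\geq 5$.

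Multiple zeta values of function fields were defined by Thakur \cite{Tha04}. For $A=\Fq[\theta]$ they are periods of $t$-motives by Anderson--Thakur \cite{AT09}, and their relations with one another are well understood \cite{Cha14,ND21,CCM23,IKLNP24,Lai26}. The result called Brown's theorem in \cite{ND21} is of this kind: it gives a small spanning set for the multiple zeta values. An ambient category for $\Fq[\theta]$ was proposed by Joshi \cite{Jos13}. The conditions that make extension groups of $A$-motives finitely generated were isolated by Gazda and studied for Tate objects in \cite{GM22}. In positive genus there are special identities \cite{LRT20} and non-vanishing results \cite{Mat24,SS26}, but we know of no description of the motives involved.

There is a reason to expect a negative answer in positive genus. Thakur's sums involve only principal ideals, and there are $2^{n-1}$ of them in weight $n$ on every curve. The motives live over the Hilbert class field, and already in weight one their number grows with the class number. We show that this discrepancy is entirely due to Frobenius, on every curve and at every level.

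\subsection{Statement of Results}
Let $X$ be a smooth projective geometrically connected curve over a finite field $\Fq$ of characteristic $p$. Let $K$ be its function field, $\infty\in X(\Fq)$, and $A$ the ring of functions regular away from $\infty$. Fix a sign function, and call monic the elements of sign $1$. Let $k$ be the algebraic closure of $K$ in $\Ci$. Let $\rho$ be the sign-normalized rank one Drinfeld module whose lattice has the form $\pi_\rho A$. It is defined over the Hilbert class field $H$.

Let $\ff$ be a non-zero ideal of $A$. For integers $n_i\geq1$ and classes $c_i\in A/\ff$, put
\[
\zeta(n_1,\dots,n_r;c_1,\dots,c_r)=\sum_{\substack{a_i\in A\text{ monic},\ a_i\equiv c_i \bmod \ff\\ \deg a_1>\dots>\deg a_r}}\frac1{a_1^{n_1}\cdots a_r^{n_r}} .
\]
This is a multiple zeta value of level $\ff$ and weight $n_1+\dots+n_r$. For $\ff=A$ these are Thakur's values. Let $\cZ_{\ff,n}$ be the $k$-span of the values of weight $n$, with $\cZ_{\ff,0}=k$. The sum $\cZ_\ff=\sum_n\cZ_{\ff,n}$ is a $k$-algebra (Lemma \ref{L:shuffle}).

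Let $E=H(\rho[\ff])$ be the narrow ray class field of conductor $\ff$. For $j\geq0$ let $O_j$ be the integral closure of $A$ in $E^{1/q^j}$. An \emph{unramified mixed Tate motive} over $O_j$ is an iterated extension of Tate objects $A(n)$ which has good reduction everywhere, is regulated, and splits at the infinite places (Definition \ref{D:MT}).

\begin{theoremx}[Theorem \ref{T:main}]
Let $\ff$ and $j$ be given. There is a power $Q$ of $p$ such that every period $x$ of every unramified mixed Tate motive over $O_j$ satisfies
\[ x^Q\in\cZ_\ff[\pi_\rho,\pi_\rho^{-1}]. \]
\end{theoremx}

The exponent $Q$ depends neither on the rank nor on the weights of the motive. Theorem \ref{T:main} also keeps track of the weights of the zeta values. The converse holds as well.

\begin{theoremx}[Theorem \ref{T:converse} and Corollary \ref{C:equal}]
Every multiple zeta value of level $\ff$ is a $k$-linear combination of periods of unramified mixed Tate motives over some $O_j$. Hence $\cZ_\ff[\pi_\rho^{\pm1}]$ and the $k$-algebra generated by all such periods have the same perfect closure in $\Ci$.
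\end{theoremx}

Every finite abelian extension of $K$ in which $\infty$ splits completely lies in one of the fields $E$. So these theorems extend explicit class field theory from algebraic numbers to mixed Tate periods. They also give algebraic relations which tie Goss's zeta values to those of Thakur.

\begin{theoremx}[Corollary \ref{C:Goss}]
Let $n\geq1$. Let $x$ be the partial zeta value at $n$ of an ideal class of $A$, or Goss's zeta value $\zeta_{O_L}(n)$ of a field $K\subset L\subset H$. Then some $p$-power of $x$ is a $k[\pi_\rho]$-linear combination of $1$ and of Thakur's multiple zeta values of $A$.
\end{theoremx}

The exponent $Q$ cannot be removed (Remark \ref{R:Q}), and we do not determine its best value. As in \cite{GN20}, the place $\infty$ has degree one.

The proof runs as follows.
\begin{itemize}
\item In Section \ref{S:ring} we encode motives as unipotent matrices over a graded ring $\cR$ of rational sections on the curve $Y$ of $E$. We keep the coefficient variable fixed and let Frobenius move the point of $Y$. This viewpoint comes from Mahler's method, as used by Denis and Pellarin \cite{Den06,Pel10}.
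\item In Section \ref{S:zeta} we place the power sums in $\cR$ by means of Anderson's log-algebraicity theorem. We then show that truncated multiple zeta values generate the function field of $Y$ up to inseparability (Theorem \ref{T:field}). This is where the non-principal classes are recovered.
\item In Section \ref{S:normal} we change basis so that the $Q$th powers of the matrix entries lie in the subring of $\cR$ given by these sums. We do so along each Frobenius orbit of $Y$, and glue by strong approximation.
\item In Section \ref{S:main} we read off the periods.
\end{itemize}

\section{Background}

\subsection{Notation}
We keep the notation of the Introduction and normalize $|a|=q^{\deg a}$. Unadorned tensor products of rings are over $\Fq$. We put $G=\Gal(E/K)$, $E_j=E^{1/q^j}$ and $\bO=\bigcup_jO_j$. In skew polynomial and power series rings, $\tau x=x^q\tau$. A sequence $(x_d)$ in $\Ci$ is \emph{rapidly decreasing} if $|x_d|^{1/d}\to0$.

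\subsection{Hayes's and Anderson's work}
We use the following facts from \cite{Hay92} and \cite[Chapter 7]{Gos96}. The module $\rho$ has coefficients in the integral closure $O_H$ of $A$ in $H$. The extension $E/K$ is abelian and unramified outside $\ff\infty$, and its places above $\infty$ have residue field $\Fq$. For a non-zero ideal $I$, let $\rho_I\in O_H\{\tau\}$ be the monic isogeny with kernel $\rho[I]$ and $\psi(I)$ its constant term. Thus $\rho_{aA}=\rho_a$ for monic $a$.

Write $\sigma_I$ for the Artin symbol on $H$, and also on $E$ when $I$ is prime to $\ff$. Every element of $G$ is such a symbol. Fix a generator $\lambda$ of $\rho[\ff]\simeq A/\ff$. Then
\begin{equation}\label{E:Hayes}
\sigma_{I'}(\rho_I)\rho_{I'}=\rho_{II'},\qquad \sigma_{I'}(\psi(I))\psi(I')=\psi(II'),\qquad \sigma_\fa(\lambda)=\rho_\fa(\lambda)
\end{equation}
for all $I,I'$ and all $\fa$ prime to $\ff$. For each non-zero ideal $\fb$, the exponential of the lattice $\pi_\rho\fb$ has coefficients in $k$. Finally, $\pi_\rho$ is transcendental over $K$ by Yu \cite{Yu86}.

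\begin{theorem}[Anderson {\cite[Theorem 3]{And96}}; see also \cite{ANT17}]\label{T:Anderson}
For $b\in O_H$ and $m\geq0$, the power series
\[ \exp_\rho\cdot\sum_{I\neq 0}\frac{\sigma_I(b)\,\rho_I(\lambda)^m}{\psi(I)}\,\tau^{\deg I} \]
is a polynomial in $O_0\{\tau\}$.
\end{theorem}

\subsection{Power sums}
For a non-zero ideal $\fb$ and $d\geq0$, let $\fb_{<d}$ be the space of its elements of degree $<d$. Put
\[ e_{\fb,d}(Z)=Z\prod_{0\neq b\in\fb_{<d}}(1-Z/b)=\sum_{i\geq0}\alpha_i(\fb,d)Z^{q^i}. \]
Then $\sum_{b\in\fb_{<d}}(Z+b)^{-1}=1/e_{\fb,d}(Z)$. As $d\to\infty$, the polynomial $e_{\fb,d}$ tends to the exponential $e_\fb$ of the lattice $\fb$. Hence
\begin{equation}\label{E:limit}
\lim_{d\to\infty}\alpha_i(\fb,d)\in k\,\pi_\rho^{q^i-1}.
\end{equation}
Let $S_d(\fb)$ be the sum of $1/b$ over the monic $b\in\fb$ of degree $d$. Comparing zeros gives $e_{\fb,d+1}=e_{\fb,d}-S_d(\fb)^{q-1}e_{\fb,d}^q$, that is,
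\begin{equation}\label{E:rec}
\alpha_i(\fb,d+1)=\alpha_i(\fb,d)-S_d(\fb)^{q-1}\alpha_{i-1}(\fb,d)^q .
\end{equation}

For $\fa$ prime to $\ff$ and $c\in A/\ff$, let $S_d(\fa,c;n)$ be the sum of $a^{-n}$ over the monic $a\in\fa$ of degree $d$ with $a\equiv c$. This set is either empty or a coset $a_0+(\fa\ff)_{<d}$. In the second case
\begin{equation}\label{E:S1}
S_d(\fa,c;1)=1/e_{\fa\ff,d}(a_0).
\end{equation}
Each factor $1-a_0/b$ has absolute value at least $q$, so $S_d(\fa,c;1)$ is rapidly decreasing. In both cases
\begin{equation}\label{E:gen}
\sum_{n\geq1}S_d(\fa,c;n)Z^{n-1}=\frac{S_d(\fa,c;1)}{1-S_d(\fa,c;1)\,e_{\fa\ff,d}(Z)} .
\end{equation}

Let $\cS_n$ be the $k$-span of the sequences
\[ d\longmapsto\sum_{d>d_1>\dots>d_r\geq0}\ \prod_iS_{d_i}(A,c_i;n_i),\qquad n_1+\dots+n_r=n, \]
with $\cS_0=k$. Their limits form $\cZ_{\ff,n}$. Let $\cD_n$ be the span of the sequences $S_d(A,c;m)x_d$ with $1\leq m\leq n$ and $x\in\cS_{n-m}$. For $n\geq1$, the difference operator $(\partial x)_d=x_{d+1}-x_d$ is a bijection $\cS_n\to\cD_n$. The next lemma is Thakur's shuffle theorem \cite{Tha10} with congruence conditions.

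\begin{lemma}\label{L:shuffle}
We have $\cS_m\cS_n\subset\cS_{m+n}$, $\cS_m\cD_n\subset\cD_{m+n}$ and $\cD_m\cD_n\subset\cD_{m+n}$. Moreover $\alpha_i(A,\cdot)\in\cS_{q^i-1}$.
\end{lemma}

\begin{proof}
By partial fractions, for $a\neq b$ the product $a^{-m}b^{-n}$ is a universal integral combination of the terms $a^{-i}(a-b)^{-l}$ and $b^{-i}(a-b)^{-l}$, with $i,l\geq1$ and $i+l=m+n$. Sum over monic $a\equiv c$ and $b\equiv c'$ of degree $d$. With $a$ or $b$ fixed, $a-b$ runs over the elements $\epsilon a'$ with $\epsilon\in\Fq^\times$ and $a'\equiv(c-c')/\epsilon$ monic of degree $<d$. Adding the terms $a=b$, we get $S_d(A,c;m)S_d(A,c';n)\in\cD_{m+n}$.

We now use induction on $m+n$. The second and third inclusions follow from this formula and from the first inclusion in lower weight. The first then follows from $\partial(xy)=x\,\partial y+y\,\partial x+\partial x\,\partial y$. The last assertion follows from \eqref{E:rec}, since $S_d(A)=\sum_cS_d(A,c;1)$.
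\end{proof}

\subsection{Mixed Tate motives}\label{S:MT}
Let $\phi$ be the endomorphism $a\otimes x\mapsto a\otimes x^q$ of $A\otimes O_j$. Let $J$ be the kernel of the multiplication map $A\otimes O_j\to O_j$, an invertible ideal. An \emph{$A$-motive} over $O_j$ is a finite projective $A\otimes O_j$-module $M$ with an isomorphism $\phi^*M[J^{-1}]\to M[J^{-1}]$. We write $\phi$ also for the associated semilinear map.

The Tate object is $A(1)=\Hom(M(\rho),\Omega^1_A\otimes O_j)$, where $M(\rho)$ is Anderson's motive of $\rho$ \cite{And86}. We put $A(n)=A(1)^{\otimes n}$. For a place $w$ of $E_j$ above $\infty$ with uniformizer $z$, the Tate algebra of $A$ over the completion $\Fq((z))$ is $A((z))$.

\begin{definition}\label{D:MT}
An \emph{unramified mixed Tate motive} over $O_j$ is an $A$-motive $M$ over $O_j$ with a finite decreasing filtration by submotives $M^n$ such that
\begin{enumerate}
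\item $M^n/M^{n+1}$ is a direct sum of copies of $A(n)$;
\item the image of $\phi^*M$ in $M[J^{-1}]$ is $\sum_nJ^{-n}M^n$;
\item at each place $w$ above $\infty$, the filtration of $M\otimes A((z))$ has a $\phi$-equivariant splitting.
\end{enumerate}
\end{definition}

For an extension of $A(0)$ by $A(n)$, condition (2) says that it is regulated, and condition (3) that it has analytic reduction at infinity. These are the conditions which define integral motivic cohomology in \cite{GM22}.

We need a concrete model of $A(1)$. Let $N=\bO\{\tau\}$ be the dual motive of $\rho$, with the action $(a\otimes x)u=\rho_aux$. Over the perfect ring $\bO$ there is a perfect pairing between $N$ and $\phi^*M(\rho)$, with values in $\Omega^1_A\otimes\bO$ and compatible with Frobenius \cite{HJ16,GM25}. Thus $N$ is an invertible $A\otimes\bO$-module, and over $\bO$ we have
\begin{equation}\label{E:Tate}
A(1)=N\tau=JN,\qquad \phi(u)=u\tau^{-1}.
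\end{equation}

\section{Constructing a graded ring connected to periods}\label{S:ring}

\subsection{The ring $\cR$}
We extend the \emph{coefficients} from $A$ to $k$. Put $F_j=\Frac(k\otimes E_j)$ and $F=\bigcup_jF_j$. The field $F$ is perfect, and $\phi$ is a $k$-linear automorphism of $F$ with $\phi(F_{j+1})=F_j$. Let $Y_j$ be the smooth projective curve over $k$ with function field $F_j$. These curves are isomorphic, and the natural maps between them are bijective. We write $Y$ for their common set of points. For $y\in Y$ we normalize $\ord_y$ so that $\ord_y(F_0^\times)=\mathbb Z$.

The set $Y$ consists of the finite set $\Sigma$ of places above $\infty$ and of the \emph{finite points}, which are the $\Fq$-algebra homomorphisms $y:\bO\to k$. Frobenius $y\mapsto y^q$ permutes $Y$, fixes each point of $\Sigma$, and satisfies
\[ \ord_y(\phi h)=q\ord_{y^q}(h). \]
Each $\gamma\in G$ defines a finite point. These points are the zeros of $J$, each of order $1$. The points $\gamma^{q^d}$, for $\gamma\in G$ and $d\in\mathbb Z$, are pairwise distinct.

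Let $T=1\in N$ and
\[ \cR=\bigoplus_{n\in\mathbb Z}\cR_n=F[T,T^{-1}],\qquad \cR_n=F\otimes_{A\otimes\bO}N^{\otimes n}. \]
We call $n$ the weight. The map $\phi$ extends to a graded $k$-algebra automorphism of $\cR$, and we write $\phi T=fT$. From now on $j$ is large enough that $f\in F_j$ and that \eqref{E:Tate} and $T$ are defined over $O_j$. This is harmless, since motives can be pulled back to a larger $O_j$. The subring $\cR^{(j)}=F_j[T^{\pm1}]$ is then stable under $\phi$. We denote by $\hR_y$ the graded ring obtained from it by completing $F_j$ at $y$.

\subsection{Values}
For $u\in\bO\{\tau,\tau^{-1}\}$ write $\log_\rho\cdot u=\sum_d\ell_d(u)\tau^d$. Then
\[ \ell_d(\rho_aux)=a\,\ell_d(u)\,x^{q^d},\qquad \ell_d(\phi u)=\ell_{d+1}(u),\qquad \ell_d(\tau^d)=1. \]
So for $d\geq0$ and $\gamma\in G$, the map $u\mapsto\gamma(\ell_d(u))$ identifies the fibre of $k\otimes_AN$ at the point $\gamma^{q^d}$ with $k$. We write $x[\gamma,d]\in k$ for the resulting value of $x\in\cR_n$ at this point, and $x[d]$ when $\gamma=1$.

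This value is defined for $d\gg0$, and for all $d\geq0$ if $x\in k\otimes_AN^{\otimes n}$. Taking values is $k$-linear and multiplicative, and
\[ (\phi x)[\gamma,d]=x[\gamma,d+1]. \]
A non-zero rational section has finitely many zeros. Hence identities between homogeneous elements of the same weight can be checked on their values for $d\gg0$.

\subsection{Valuations}
For a finite point $y$ and $x\in\cR_n$, let $\mu_y(x)$ be the order at $y$ of $x$ as a rational section of $N^{\otimes n}$. By \eqref{E:Tate} we have $\phi(N)=\phi(J)^{-1}N$, so that
\begin{equation}\label{E:mu}
\mu_y(\phi x)=q\mu_{y^q}(x)-n\ord_y(\phi J).
\end{equation}
Put $m_y=\sum_{i\geq1}\ord_y(\phi^iJ)$. This equals $q^i$ if $y^{q^i}\in G$ with $i\geq1$, and $0$ otherwise. We define
\[ \nu_y(x)=\mu_y(x)+nm_y\quad(y\text{ finite}),\qquad \nu_w(hT^n)=\ord_w(h)+\frac{n\ord_w(f)}{q-1}\quad(w\in\Sigma). \]
These are valuations on homogeneous elements, and they extend to $\hR_y$. For every $y\in Y$ we have
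\begin{equation}\label{E:nu}
\nu_y(\phi x)=q\,\nu_{y^q}(x).
\end{equation}

For a non-periodic point $y$ and $h\in F^\times$, put $\varepsilon_y(h)=\sum_{i\in\mathbb Z}q^i\ord_{y^{q^i}}(h)$.

\begin{lemma}\label{L:orbit}
Let $x\in\cR_n$ be non-zero. Then $\varepsilon_y(\phi x/x)$ equals $-nq^{-d}$ if $y=\gamma^{q^d}$ with $\gamma\in G$, and equals $0$ for all other non-periodic $y$. In particular $\phi x\notin kx$ when $n\neq0$.
\end{lemma}

\begin{proof}
By \eqref{E:mu} we have $\ord_y(\phi x/x)=q\mu_{y^q}(x)-\mu_y(x)-nq\ord_{y^q}(J)$. The terms in $\mu$ telescope in the sum defining $\varepsilon_y$.
\end{proof}

\subsection{The infinite places}
Let $w\in\Sigma$, with uniformizer $z\in E_j$. Then $\hR_w=k((z))[T^{\pm1}]$ and $\phi z=z^q$. We call $hT^n$ \emph{convergent} if the Laurent series $h$ converges on a punctured disc in $\Ci$. Homogeneous elements of $\cR^{(j)}$ are convergent. Choose $\gamma\in G$ such that the embedding $\gamma:E\to\Ci$ induces $w$. The formula
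\[ (hT^n)[\gamma,d]=h\big(\gamma(z)^{q^d}\big)\,T[\gamma,d]^n\qquad(d\gg0) \]
extends the values to all convergent elements.

\begin{lemma}\label{L:infinity}
Let $x\in\hR_w$ be homogeneous and non-zero.
\begin{enumerate}
\item If $x$ is convergent, then $\log|x[\gamma,d]|=\nu_w(x)\,q^{d+j}\log|\gamma(z)|+O(d)$. In particular, $\nu_w(x)>0$ if and only if $x[\gamma,d]$ is rapidly decreasing.
\item If $x-\phi x$ is convergent, then so is $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear in weight $0$. For $x=T$ it follows by summing the logarithms of the absolute values of $T[\gamma,d+1]/T[\gamma,d]=f[\gamma,d]$.

For (2), subtract finitely many terms from $x$ so that $\nu_w(x)>0$. Then $x=\sum_{i\geq0}\phi^i(b)$, where $b=x-\phi x=hT^n$ is convergent and $\nu_w(b)>0$. We have
\[ \phi^i(b)/T^n=h(z^{q^i})\prod_{l<i}f(z^{q^l})^n . \]
On a small circle $|z|=r$, the logarithm of the norm of this function is $\nu_w(b)q^{i+j}\log r+O(i)$. So the sum converges on every small circle.
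\end{proof}

\subsection{Period matrices}\label{S:periods}
Fix integers $n_1\geq\dots\geq n_r$. For a graded ring $\cB$, possibly without unit, let $\cU(\cB)$ be the group of matrices $1+(x_{il})$ with $x_{il}\in\cB_{n_i-n_l}$ if $n_i>n_l$, and $x_{il}=0$ otherwise.

Let $M$ be as in Definition \ref{D:MT}. Split it as a module, $M=\bigoplus_iA(n_i)$. Its Frobenius is then that of the direct sum followed by a matrix $U\in\cU(\cR^{(j)})$. Since $J^{-n}A(n)=N^{\otimes n}$, conditions (2) and (3) become:
\begin{enumerate}
\item[(2$'$)] $U_{il}\in N^{\otimes(n_i-n_l)}$ whenever $n_i>n_l$;
\item[(3$'$)] for each $w\in\Sigma$ there is $g_w\in\cU(\hR_w)$, with entries in the modules $A(n_i-n_l)\otimes A((z))$, such that $g_w=U\phi(g_w)$.
\end{enumerate}
Conversely, every such $U$ defines an unramified mixed Tate motive.

Let $w_1$ be the place induced by $E\subset\Ci$, and put $g=g_{w_1}$. We have $g-\phi g=(U-1)\phi g$. By Lemma \ref{L:infinity}(2) and induction on the weight, the entries of $g$ are convergent. The \emph{period matrix} of $M$ is
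\begin{equation}\label{E:Psi}
\Psi_M=U[0]U[1]\cdots U[d-1]\;g[d]\;\Pi,\qquad \Pi=\diag(\pi_\rho^{n_1},\dots,\pi_\rho^{n_r}),
\end{equation}
for any $d\gg0$. A \emph{period} of $M$ is a $k$-linear combination of its entries.

This is the usual notion \cite{And86,HJ16}. Indeed, let $\omega\neq 0$ be a $\phi$-invariant section of $A(1)$ over the Tate algebra of $\Ci$. The columns of $g\diag(\omega^{n_i})$ form a $K$-basis of the rational Betti realization. One continues them analytically by their functional equation and evaluates them in the de Rham realization $\phi^*M/J\phi^*M$. The value of $\omega$ is an algebraic multiple of $\pi_\rho$, and this gives \eqref{E:Psi}. Other choices multiply $\Psi_M$ on both sides by elements of $\GL_r(k)$.

We will use the following observation twice. Let $U\in\cU(\cR^{(j)})$, and suppose that the entries of $U-1$ have $\nu_w>0$. Then $g_w=U\phi(U)\phi^2(U)\cdots$ exists in $\cU(\hR_w)$ and solves $g_w=U\phi(g_w)$. For $w=w_1$, Lemma \ref{L:infinity} shows that it is convergent and that $g_{w_1}[d]\to1$. Hence
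\begin{equation}\label{E:product}
g_{w_1}[d]=U[d]\,U[d+1]\cdots\qquad(d\gg0).
\end{equation}

\section{Constructing sections connected to zeta values}\label{S:zeta}

\subsection{An application of Anderson's work}

\begin{proposition}\label{P:letters}
Let $\fa$ be prime to $\ff$ and $c\in A/\ff$. There is $s_{\fa,c}\in k\otimes_AN$ such that $s_{\fa,c}[d]=S_d(\fa,c;1)$ for all $d\geq0$ and $\nu_w(s_{\fa,c})>0$ for all $w\in\Sigma$. The elements $s_c=s_{A,c}$ satisfy
\begin{equation}\label{E:conj}
s_c[\sigma_\fa,d]=\psi(\fa)\,S_{d+\deg\fa}(\fa,c;1).
\end{equation}
\end{proposition}

\begin{proof}
The pairs $t(I)=(\sigma_I|_H,\rho_I(\lambda))$ form a finite set. The functions $(\sigma,x)\mapsto\sigma(b)x^m$ span all the $k$-valued functions $\Phi$ on this set. By Theorem \ref{T:Anderson} and \eqref{E:Hayes}, for each $\Phi$ there is $s_\Phi\in k\otimes_AN$ with
\begin{equation}\label{E:sPhi}
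s_\Phi[\sigma_\fa,d]=\psi(\fa)\sum_{\deg I=d}\frac{\Phi(t(I\fa))}{\psi(I\fa)}
\end{equation}
for all $\fa$ prime to $\ff$. The indicator function of $(1,\rho_c(\lambda))$ gives $s_c$ and \eqref{E:conj}.

Now let $\Phi$ be the indicator function of $(\sigma_\fa^{-1}|_H,\sigma_\fa^{-1}\rho_c(\lambda))$. It selects the ideals $I$ such that $I\fa=aA$ with $a\equiv c$ monic. For these, $a=\sigma_\fa^{-1}(\psi(\fa))\psi(I)$. So $s_\Phi[d]$ is a non-zero constant multiple of $S_{d+\deg\fa}(\fa,c;1)$, and we take for $s_{\fa,c}$ a multiple of $s_\Phi\tau^{\deg\fa}$.

Every pair $t(I)$ has this form for some $\fa$ and $c$. Hence $s_\Phi[d]$ is rapidly decreasing for every $\Phi$. By \eqref{E:Hayes}, both $t(I\fa)$ and $\psi(I\fa)/\psi(I)$ depend on $I$ only through $t(I)$. So every sequence \eqref{E:sPhi} is of the form $s_{\Phi'}[d]$, and is rapidly decreasing. Lemma \ref{L:infinity}(1) gives $\nu_w(s_\Phi)>0$ for all $w$, and \eqref{E:nu} gives the same for $s_{\fa,c}$.
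\end{proof}

We put $s=\sum_cs_c$. Then $s[d]=S_d(A)$ and $s[\sigma_\fa,d]=\psi(\fa)S_{d+\deg\fa}(\fa)$.

\subsection{Multiple zeta values as periods}
The motives in the next proof have the same shape as those of Anderson--Thakur \cite{AT09} and Chang \cite{Cha14}.

\begin{theorem}\label{T:converse}
Let $\fa_1,\dots,\fa_r$ be ideals prime to $\ff$. Every number
\[ \sum_{d_1>\dots>d_r\geq0}\ \prod_iS_{d_i}(\fa_i,c_i;n_i) \]
is a $k$-linear combination of periods of unramified mixed Tate motives over some $O_j$, whose graded pieces $A(n)$ all have $n\geq0$.
\end{theorem}

\begin{proof}
Consider iterated sums, truncated below $d$, of non-constant monomials in the sequences $S_d(\fa,c;1)$. Together with the constants they span an algebra, as one sees by splitting the range of summation of a product. By \eqref{E:rec}, this algebra contains the sequences $\alpha_i(\fa\ff,d)$, because $S_d(\fa\ff)=S_d(\fa,0;1)$. By \eqref{E:gen} and induction on $r$, it contains the truncations of the given sum.

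Write $s_{\fa,c}=\sum_l\kappa_lu_l$, with $u_l\in N$ and with $\kappa_l\in k$ linearly independent over $K$. The expansions of $u_l/T$ at the places $w$ have coefficients in $K$, so $\nu_w(u_l)>0$ for all $l$ and $w$. The given number is therefore a $k$-linear combination of sums
\begin{equation}\label{E:iter}
\sum_{0\leq d_1<\dots<d_t}x_1[d_1]\cdots x_t[d_t],\qquad x_i\in N^{\otimes m_i},\quad m_i\geq1,
\end{equation}
in which $\nu_w(x_i)>0$ for all $w\in\Sigma$.

Take the $t+1$ weights $m_i+\dots+m_t$ for $1\leq i\leq t+1$, the last one being $0$. Let $U-1$ have superdiagonal $(x_1,\dots,x_t)$ and no other non-zero entry. Then (2$'$) holds. The ideal $J$ becomes the unit ideal in $A((z))$. Hence $N^{\otimes n}\otimes A((z))=A(n)\otimes A((z))$, and this module is $\phi$-stable and complete for $\nu_w$. So the product $U\phi(U)\cdots$ satisfies (3$'$) at every $w$. By \eqref{E:product}, the upper right entry of the period matrix is \eqref{E:iter}.
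\end{proof}

\subsection{The truncated exponential}
Write $e_d=e_{A,d}$, viewed in $k\{\tau\}$. Its coefficients are iterated sums by \eqref{E:rec}. We show that they are also values of elements of $\cR$.

Let $a\in A$ be monic of degree $m\geq1$. By \eqref{E:rec} we have $e_{d+m}=\Theta[d]e_d$, where
\[ \Theta=\big(1-\phi^{m-1}(s)^{q-1}\tau\big)\cdots\big(1-\phi(s)^{q-1}\tau\big)\big(1-s^{q-1}\tau\big). \]
Comparing zeros and linear terms, we find for $d\gg0$
\begin{equation}\label{E:mult}
\Theta[d]\,e_d\,a=P_d\,e_d,\qquad P_d(Z)=aZ\prod_{b}\Big(1-\frac{Z}{e_d(b/a)}\Big).
\end{equation}
Here $b$ runs over fixed representatives of the non-zero classes of $A/aA$.

\begin{proposition}\label{P:alpha}
There are $\alpha_i\in\cR_{q^i-1}$ with $\alpha_i[d]=\alpha_i(A,d)$ for $d\gg0$. They are non-zero, and they satisfy $\alpha_0=1$ and
\begin{equation}\label{E:alpha}
\phi\alpha_i=\alpha_i-s^{q-1}\alpha_{i-1}^q .
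\end{equation}
The elements $\alpha_1^{q+1}$ and $\alpha_2$ are linearly independent over $k$.
\end{proposition}

\begin{proof}
Let $E'$ and $\cR'=F'[T^{\pm1}]\supset\cR$ be the objects attached to the conductor $a\ff$. Let $a_0$ be monic of degree $d\gg0$. Then
\[ \frac1{e_d(b/a)+S_d(A)^{-1}}=\frac1{e_d(b/a+a_0)}=a\sum_{\substack{a'\equiv b\bmod a\\ a'\text{ monic},\ \deg a'=d+m}}\frac1{a'} . \]
By Proposition \ref{P:letters} for $a\ff$, the right side is the value of a non-zero element of $\cR'_1$. Hence $e_d(b/a)$ is the value of a non-zero element of $\cR'_{-1}$. It follows that $P_d=P[d]$ for a polynomial $P$ in $\tau$ whose coefficient of $\tau^i$ lies in $\cR'_{q^i-1}$.

The coefficient of $\tau^i$ in \eqref{E:mult} expresses $(a^{q^i}-a)\alpha_i(A,d)$ as a polynomial in the $\alpha_l(A,d)$ with $l<i$ and in the coefficients of $\Theta[d]$ and $P[d]$. This polynomial is homogeneous of weight $q^i-1$. By induction we obtain $\alpha_i\in\cR'_{q^i-1}$. Relation \eqref{E:alpha} follows from \eqref{E:rec}, and it shows by induction that $\alpha_i\neq0$.

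The group $\Gal(E'/E)$ acts on $\cR'$. It fixes $T$, commutes with $\phi$, and has fixed ring $\cR$. Suppose that $\alpha_{i-1}\in\cR$, and let $\gamma$ lie in this group. By \eqref{E:alpha}, the element $\gamma\alpha_i-\alpha_i$ is $\phi$-invariant, so it vanishes by Lemma \ref{L:orbit}. Thus $\alpha_i\in\cR$.

Finally, suppose that $\alpha_2=\kappa\alpha_1^{q+1}$ with $\kappa\in k$, and put $h=s^{q-1}/\alpha_1$. Applying $\phi$ gives $\kappa-h=\kappa(1-h)^{q+1}$, so $h\in k$. Then $\phi\alpha_1=(1-h)\alpha_1$ contradicts Lemma \ref{L:orbit}.
\end{proof}

\begin{corollary}\label{C:invariant}
We have $\nu_{w_1}(\alpha_i)\geq0$ for all $i$. If $x\in\hR_{w_1}$ has weight $n$ and $\phi x=x$, then $x$ is convergent and $x[d]\in k\pi_\rho^n$ for $d\gg0$.
\end{corollary}

\begin{proof}
The sequences $\alpha_i[d]$ are bounded, so the first assertion follows from Lemma \ref{L:infinity}(1). The limit of $\alpha_1[d]$ is $-\sum_dS_d(A)^{q-1}$, which has absolute value $1$. By \eqref{E:limit} it lies in $k^\times\pi_\rho^{q-1}$. Hence $\phi\alpha_1/\alpha_1$ takes the value $1$ at $w_1$, and
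\[ \Omega=\alpha_1\prod_{i\geq0}\phi^i(\phi\alpha_1/\alpha_1) \]
is a $\phi$-invariant element of $\hR_{w_1}$. Both $x$ and $\Omega$ are convergent by Lemma \ref{L:infinity}(2). The sequence $\Omega[d]$ is eventually constant, equal to $\lim\alpha_1[d]$. Now $x^{q-1}/\Omega^n$ is a $\phi$-invariant element of $k((z))$, so it lies in $k$. The result follows on taking values.
\end{proof}

\subsection{Recovering the ray class field}
Let $L\subset F$ be the field of quotients of homogeneous elements of equal weight of the ring $k[s_c,\alpha_i: c\in A/\ff,\ i\geq1]$.

\begin{theorem}\label{T:field}
The extension $F/L$ is purely inseparable.
\end{theorem}

\begin{proof}
Let $m_0=\max(2g_X,1)$, where $g_X$ is the genus of $X$. The ring $A$ has elements of each degree $m\geq m_0$.

\emph{Step 1: $(\phi^ms/s)^{q-1}\in L$ for all $m\geq m_0$.}
Let $a$ be monic of degree $m$. Use a tilde for conjugation by $s$, so that
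\[ \widetilde e=\sum_i\alpha_is^{1-q^i}\tau^i\in L\{\!\{\tau\}\!\},\qquad\widetilde\Theta=s\Theta s^{-1}\in F\{\tau\}. \]
Put $B=\widetilde e\,a\,\widetilde e^{\,-1}\in L\{\!\{\tau\}\!\}$. By \eqref{E:mult}, the series $\widetilde\Theta B=\widetilde P$ is a polynomial of degree $m$.

The set of $\Theta'\in F\{\tau\}$ such that $\Theta'B$ is a polynomial is a left ideal. Let $\Theta_1$ be a generator, and put $P_1=\Theta_1B$. Then $\widetilde\Theta=\Lambda\Theta_1$ and $\widetilde P=\Lambda P_1$ for some non-zero $\Lambda\in F\{\tau\}$. These two identities involve finitely many coefficients, so we may take their values at any $d\gg0$. Cancelling $\Lambda[d]$ in \eqref{E:mult} gives
\[ \Theta_1[d]\,\widetilde e_d\,a=P_1[d]\,\widetilde e_d,\qquad \widetilde e_d=S_d(A)\,e_d\,S_d(A)^{-1}. \]
Hence $\Theta_1[d]\widetilde e_d$ vanishes on $S_d(A)(A_{<d}+aA_{<d})$. For $d\gg0$ we have $A_{<d}+aA_{<d}=A_{<d+m}$, which contains $A_{<d}$ with index $q^m$. So $\deg\Theta_1\geq m$.

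It follows that $\widetilde\Theta$ is the only polynomial of degree $\leq m$ with constant term $1$ whose product with $B$ has no term of degree $>m$. These conditions are linear equations over $L$. Therefore $\widetilde\Theta\in L\{\tau\}$. Its coefficient of $\tau$ is $-\sum_{i<m}(\phi^is/s)^{q-1}$, and we conclude by comparing $m$ and $m+1$.

\emph{Step 2: the subfield $K_k=\Frac(k\otimes K)$ of $F_0$ consists of elements purely inseparable over $L$.}
Put $x=\phi^{m_0}(s)^{q-1}$ and $h=\phi x/x$, and choose $j$ with $h\in F_j$. By Step 1, the field $L_0=k(h,\phi h,\phi^2h,\dots)$ is contained in $L$. It is $\phi$-stable, and it differs from $k$ by Lemma \ref{L:orbit}. Let $e$ be maximal with $L_0\subset F_j^{p^e}$, and put $L_1=L_0^{1/p^e}$. Then $\phi L_1\subset L_1$, and $F_j/L_1$ is finite and separable.

Let $\varpi:Y_j\to Y'$ be the corresponding map of curves. Frobenius descends to an endomorphism of $Y'$. Comparing degrees and separable degrees shows that this endomorphism is purely inseparable of degree $q$, hence bijective. Comparing ramification indices shows that the ramification locus of $\varpi$ is stable under Frobenius. This locus is finite, so it consists of periodic points.

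Consequently $y\mapsto\varepsilon_y(h)$ is defined and constant on the fibre of $\varpi$ through any non-periodic point. By Lemma \ref{L:orbit}, the fibre through $\gamma^{q^d}$ is contained in $\{\gamma'^{\,q^d}:\gamma'\in G\}$. For $b\in K$, the function $1\otimes b$ takes the value $b^{q^d}$ at all these points. It is thus constant on infinitely many fibres of the separable map $\varpi$, so it lies in $L_1$. This proves Step 2.

The field $F$ is Galois with group $G$ over the perfect closure of $K_k$. By Step 2, it remains to show that an element $\gamma=\sigma_\fa$ of $G$ which fixes $L$ is trivial. Such an element satisfies
\begin{equation}\label{E:fix}
h'[\gamma,d]=h'[d]\qquad(h'\in L,\ d\gg0).
\end{equation}

\emph{Step 3: $\fa$ is principal.}
Apply \eqref{E:fix} to $h$ and use \eqref{E:conj}. We obtain $\kappa\in k^\times$ with
\[ S_{d+\deg\fa}(\fa)^{q-1}=\kappa^{q-1}S_d(A)^{q-1}\qquad(d\gg0). \]
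We claim that
\[ D_i(d)=\alpha_i(\fa,d+\deg\fa)-\kappa^{q^i-1}\alpha_i(A,d) \]
vanishes for $d\gg0$. This is clear for $i=0$. If it holds for $i-1$, then \eqref{E:rec} shows that $D_i(d)$ is eventually equal to a constant in $k$. By \eqref{E:limit}, this constant lies in $k\pi_\rho^{q^i-1}$. It is therefore zero, since $\pi_\rho$ is transcendental. In the limit we get $e_\fa(Z)=\kappa^{-1}e_A(\kappa Z)$, so $\fa=\kappa^{-1}A$.

\emph{Step 4: $\gamma=1$.}
Write $\fa=aA$ with $a$ monic. By \eqref{E:conj} we have $s[\gamma,d]=s[d]$ and $s_1[\gamma,d]=S_d(A,a^{-1};1)$, where $a^{-1}$ is taken in $A/\ff$. Applying \eqref{E:fix} to $s_1/s$ gives $S_d(A,a^{-1};1)=S_d(A,1;1)$ for $d\gg0$. By \eqref{E:S1}, this means that $e_{\ff,d}(a_0)=e_{\ff,d}(a_1)$ for some $a_0\equiv a^{-1}$ and $a_1\equiv1$. Hence $a_0-a_1\in\ff$, and $a\equiv1\bmod\ff$. So $\gamma$ fixes $H$ and $\lambda$.
\end{proof}

\section{A normal form for mixed Tate motives}\label{S:normal}

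Let $R\subset\cR$ be the $k$-algebra generated by the $s_c$ and by finitely many of the $\alpha_i$, including $\alpha_1$ and $\alpha_2$. Let $L_R$ be its field of quotients of weight $0$. By Theorem \ref{T:field} we can choose $R$ so that $F/L_R$ is purely inseparable. We take $j$ large enough that $R\subset\cR^{(j)}$.

\begin{theorem}\label{T:normal}
For each such $j$ there are $j'\geq j$ and a power $Q$ of $p$ with the following property. For all weights $n_1\geq\dots\geq n_r$ and every $U\in\cU(\cR^{(j)})$ satisfying \textup{(2$'$)} and \textup{(3$'$)}, there is $\Gamma\in\cU(\cR^{(j')})$ such that every entry $x$ of $\Gamma^{-1}U\phi(\Gamma)-1$ satisfies $x^Q\in sR$.
\end{theorem}

\subsection{Local conditions}
Let $x_1,\dots,x_t$ be the chosen generators of $R$. For $y\in Y$ put
\[ \delta_y=\min_i\frac{\nu_y(x_i)}{\wt x_i},\qquad \delta'_y=\frac{\min\big(\nu_y(\alpha_1^{q+1}),\nu_y(\alpha_2)\big)}{q^2-1}. \]
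Both numbers equal $m_y$ for all but finitely many $y$. For $x$ of weight $n$ put
\[ \beta_y(x)=\nu_y(x)-n\delta_y,\qquad\beta'_y(x)=\nu_y(x)-n\delta'_y . \]
Thus $\beta_y=\beta'_y=\mu_y$ for all but finitely many $y$.

By \eqref{E:alpha}, the ring $R$ contains $\alpha_1^{q+1}$, $\alpha_2$ and their images under $\phi$. With \eqref{E:nu}, this gives $\delta'_y\geq\delta_y$ and $q\delta'_{y^q}\geq\delta_y$. Hence in positive weights
\begin{equation}\label{E:beta}
\beta_y(x)\geq\beta'_y(x),\qquad\beta_y(\phi x)\geq q\,\beta'_{y^q}(x).
\end{equation}

\begin{lemma}\label{L:conductor}
There is a finite set $\cE\subset Y$ with the following property. For each $j'\geq j$ there is a power $Q$ of $p$ such that $x^Q\in sR$ whenever $x\in\cR^{(j')}$ is homogeneous of positive weight, $\beta_y(x)\geq0$ for all $y$, and $\beta_y(x)>0$ for $y\in\cE$.
\end{lemma}

\begin{proof}
First let $x\in L_R[s]$ have weight $n\geq0$, with $\beta_y(x)\geq0$ for all $y$. We show that $x$ is integral over $R$. Let $m$ be a common multiple of the weights of the $x_i$. The elements $v_i=x_i^{m/\wt x_i}$ generate a line bundle $\mathcal L$ on the smooth projective curve with function field $L_R$. The hypothesis says that $x^m$ is a global section of $\mathcal L^n$. The $v_i$ define a morphism to a projective space, so $\bigoplus_{n\geq0}H^0(\mathcal L^n)$ is a finite module over $k[v_1,\dots,v_t]$. This proves the assertion.

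The normalization of $R$ is a finite $R$-module. So there is a non-zero homogeneous $x_0\in sR$ such that $x_0x\in sR$ for all $x$ as above. Let $\cE$ be the finite set where $\beta_y(x_0)\neq0$.

The values of $\beta_y$ on homogeneous elements of $\cR^{(j')}$, for $y\in\cE$, lie in $\frac1{m'}\mathbb Z$ for some integer $m'\geq1$. Choose $Q$ such that
\[ F_{j'}^Q\subset L_R,\qquad Q\geq\wt x_0,\qquad Q\geq m'\beta_y(x_0)\ \text{ for all }y\in\cE. \]
Let $x$ be as in the statement. Then $x^Q/x_0$ lies in $L_R[s]$ and has $\beta_y\geq0$ everywhere. Hence $x^Q\in sR$.
\end{proof}

Let $\cE'=\cE\cup\{y^q:y\in\cE\}$. In the rest of this section, $\hR_y$ denotes the completion of $\cR^{(j')}$. We define two graded subrings of $\hR_y$, concentrated in positive weights, by conditions on homogeneous elements:
\begin{align*}
\cB_y&:\quad \beta_y(x)\geq0,\ \text{ with strict inequality if }y\in\cE,\\
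\cA_y&:\quad \beta'_y(x)\geq0,\ \text{ with strict inequality if }y\in\cE'.
\end{align*}
By \eqref{E:beta} we have
\begin{equation}\label{E:AB}
\cA_y\subset\cB_y,\qquad\phi(\cA_{y^q})\subset\cB_y .
\end{equation}

\subsection{Strong approximation}

\begin{lemma}\label{L:approx}
If $j'$ is large enough, the following holds for all weights $n_1\geq\dots\geq n_r$. Given $g_y\in\cU(\hR_y)$, equal to $1$ for all but finitely many $y$, there is $\Gamma\in\cU(\cR^{(j')})$ with $g_y^{-1}\Gamma\in\cU(\cA_y)$ for every $y$.
\end{lemma}

\begin{proof}
Consider the divisor $D=\sum_y\beta'_y(T)\,y$, which has rational coefficients. Up to a divisor of degree zero, $(q^2-1)D$ is the divisor of poles of $\alpha_2/\alpha_1^{q+1}$. This function is not constant by Proposition \ref{P:alpha}, so $\deg D>0$.

For $n\geq1$, the weight $n$ parts of the $\cA_y$ define a line bundle on $Y_{j'}$. Its degree is at least
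\[ q^{j'}n\deg D-\#(\cE'\cup\operatorname{supp}D). \]
The genus of $Y_{j'}$ does not depend on $j'$. So for $j'$ large, all these line bundles have vanishing $H^1$. This means that the map
\begin{equation}\label{E:surj}
\cR^{(j')}_n\longrightarrow\bigoplus_y(\hR_y)_n/(\cA_y)_n
\end{equation}
is surjective for every $n\geq1$.

We now choose the entries $\Gamma_{il}$ by induction on $n_i-n_l$. We have
\[ (g_y^{-1}\Gamma)_{il}=\Gamma_{il}+\sum_{b:\ n_b<n_i}(g_y^{-1})_{ib}\,\Gamma_{bl}. \]
The sum involves only entries already chosen, and it vanishes for all but finitely many $y$. By \eqref{E:surj} we can choose $\Gamma_{il}$ so that the left side lies in $\cA_y$ for every $y$.
\end{proof}

\subsection{Periodic points}
Good reduction is used in the next lemma.

\begin{lemma}\label{L:periodic}
Let $U$ satisfy \textup{(2$'$)}. On each periodic orbit of finite points there are $g_y\in\cU(\hR_y)$ with $g_y=U\phi(g_{y^q})$.
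\end{lemma}

\begin{proof}
Let $y$ have period $e$. It suffices to solve $g_y=U\phi(U)\cdots\phi^{e-1}(U)\,\phi^e(g_y)$. On the orbit we have $\nu=\mu$, so the entries of the $\phi^i(U)$ have $\nu_y\geq0$. By induction on the weight, it is enough to show that $1-\phi^e$ is surjective on $\{x\in(\hR_y)_n:\nu_y(x)\geq0\}$ for every $n\geq1$.

On the subspace where $\nu_y>0$, the geometric series inverts $1-\phi^e$, by \eqref{E:nu}. The quotient by this subspace is the fibre of $N^{\otimes n}$ at $y$. The image of $y:\bO\to k$ is $\mathbb F_{q^e}$, and the reduction of $N$ is the invertible $A\otimes\mathbb F_{q^e}$-module $\mathbb F_{q^e}\{\tau\}$. Right multiplication by $\tau^e$ is a linear endomorphism of this module, which is injective and not surjective. It is therefore multiplication by a non-zero non-unit $\kappa$.

The map $A\otimes\mathbb F_{q^e}\to k$ is injective, so the image of $\kappa$ is not a root of unity. Thus $\phi^e$ acts on the fibre by $\kappa^{-n}\neq1$.
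\end{proof}

\subsection{Proof of Theorem \ref{T:normal}}
Choose a finite set $\cE_0$ containing $\Sigma$, $\cE$ and all the finite points with $\delta_y\neq m_y$. For $y\notin\cE_0$ we have $\beta_y=\mu_y$, so (2$'$) gives $U\in\cU(\cB_y)$.

Enlarge $\cE_0$ so that it is a union of periodic orbits and of segments $\{y_0,\dots,y_{l-1}\}$, where $y_i=y_0^{q^i}$, lying in distinct non-periodic orbits. On a given non-periodic orbit, $m_y$ vanishes far enough forward. So we may also require that $m_{y_l}=0$ for each segment. Choose $j'$ as in Lemma \ref{L:approx} and at least $j+l$ for each segment, and let $Q$ be given by Lemma \ref{L:conductor}. None of these choices depends on $U$ or on the weights.

We construct matrices $g_y\in\cU(\hR_y)$ such that
\begin{equation}\label{E:local}
g_y^{-1}U\phi(g_{y^q})\in\cU(\cB_y)\qquad\text{for all }y\in Y.
\end{equation}
On $\Sigma$ we use (3$'$), and on the other periodic orbits in $\cE_0$ we use Lemma \ref{L:periodic}. On a segment we put
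\[ g_{y_0}=1,\qquad g_{y_{i+1}}=\phi^{-1}(U^{-1}g_{y_i})\in\cU(\cR^{(j')})\qquad(0\leq i<l). \]
At all other points we put $g_y=1$.

For $y\in\cE_0$, the left side of \eqref{E:local} is $1$. For $y\notin\cE_0$ it is $U$, except at the points $y_l$, where it is $g_{y_l}^{-1}U$. By (2$'$), the entries of $U$ have $\nu_y\geq0$ at every finite point $y$. By \eqref{E:nu} this property is preserved by $\phi^{-1}$, so it holds for the entries of $g_{y_l}^{-1}U$. Finally $y_l\notin\cE$ and $\delta_{y_l}=m_{y_l}=0$, so $\cB_{y_l}$ is defined by the condition $\nu_{y_l}\geq0$. This proves \eqref{E:local}.

Lemma \ref{L:approx} gives $\Gamma$ with $\Gamma=g_ya_y$ and $a_y\in\cU(\cA_y)$ for every $y$. By \eqref{E:AB} and \eqref{E:local},
\[ \Gamma^{-1}U\phi(\Gamma)=a_y^{-1}\cdot g_y^{-1}U\phi(g_{y^q})\cdot\phi(a_{y^q})\in\cU(\cB_y) \]
for every $y$. The theorem now follows from Lemma \ref{L:conductor}. \qed

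\section{Periods and Goss's zeta values}\label{S:main}

\subsection{Periods of mixed Tate motives}

\begin{theorem}\label{T:main}
Let $\ff$ and $j$ be given. There is a power $Q$ of $p$ with the following property. Let $M$ be an unramified mixed Tate motive over $O_j$ with graded pieces $A(n_1),\dots,A(n_r)$. Then
\[ \Psi_M=B\,W\diag(\pi_\rho^{n_1},\dots,\pi_\rho^{n_r})\,C,\qquad B,C\in\GL_r(k), \]
where $W_{il}^Q\in\cZ_{\ff,Q(n_i-n_l)}$ if $n_i>n_l$, and the other entries of $W$ are those of the identity matrix. In particular, the $Q$th power of every period of $M$ lies in $\cZ_\ff[\pi_\rho^{\pm1}]$. It lies in $\cZ_\ff[\pi_\rho]$ if all the $n_i$ are non-negative.
\end{theorem}

\begin{proof}
We may increase $j$. Take $j'$ and $Q$ from Theorem \ref{T:normal}. Let $U$ and $g$ be attached to $M$ as in Section \ref{S:periods}, and let $V=\Gamma^{-1}U\phi(\Gamma)$ be the normal form.

By Proposition \ref{P:letters} and Corollary \ref{C:invariant}, homogeneous elements of $sR$ have $\nu_{w_1}>0$. So the same holds for the entries of $V-1$, and $g'=V\phi(V)\phi^2(V)\cdots$ exists. The matrices $\Gamma g'$ and $g$ both solve the equation $g=U\phi(g)$. Hence $(\Gamma g')^{-1}g$ is $\phi$-invariant. By Corollary \ref{C:invariant}, its value at $d\gg0$ is $\Pi C\Pi^{-1}$ for some $C\in\GL_r(k)$. With \eqref{E:product} we obtain
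\begin{equation}\label{E:final}
g[d]\,\Pi=\Gamma[d]\,\big(V[d]V[d+1]\cdots\big)\,\Pi\,C\qquad(d\gg0).
\end{equation}

Let $x$ be an entry of $V-1$ of weight $n\geq1$. Write $x^Q=sP(s_c,\alpha_i)$, with $P$ a weighted homogeneous polynomial over $k$. For every $d\geq0$ define $x_d\in k$ by
\[ x_d^Q=S_d(A)\,P\big(S_d(A,c;1),\alpha_i(A,d)\big). \]
Then $x_d=x[d]$ for $d\gg0$, and the sequence $(x_d^Q)$ lies in $\cD_{Qn}$ by Lemma \ref{L:shuffle}. Let $V_d$ be the unipotent matrix with these entries, and put $W=V_0V_1V_2\cdots$. Formulas \eqref{E:Psi} and \eqref{E:final} give $\Psi_M=BW\Pi C$ with $B\in\GL_r(k)$.

For $n_i>n_l$, the number $W_{il}^Q$ is a finite sum of series
\[ \sum_{0\leq d_1<\dots<d_t}x_{1,d_1}^Q\cdots x_{t,d_t}^Q, \]
where $x_1,\dots,x_t$ are entries of $V-1$ whose weights add up to $n_i-n_l$. By Lemma \ref{L:shuffle} and induction on $t$, the truncations of such a series lie in $\cS_{Q(n_i-n_l)}$. Its sum therefore lies in $\cZ_{\ff,Q(n_i-n_l)}$.
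\end{proof}

\begin{corollary}\label{C:equal}
The algebra $\cZ_\ff[\pi_\rho^{\pm1}]$ is contained in the $k$-algebra generated by the periods of the unramified mixed Tate motives over all the rings $O_j$. The two algebras have the same perfect closure in $\Ci$.
\end{corollary}

\begin{proof}
The numbers $\pi_\rho^{\pm1}$ are periods of $A(\pm1)$, so the inclusion follows from Theorem \ref{T:converse}. The second assertion follows from Theorem \ref{T:main}.
\end{proof}

\subsection{Relations with Goss's zeta values}
Let $I\mapsto[I]\in k^\times$ be Goss's homomorphism on fractional ideals, so that $[aA]=a$ for monic $a$ (see \cite[Section 8.2]{Gos96}). For $\gamma\in G$ and $n\geq1$, the partial zeta value $\zeta(\gamma,n)$ is the sum of $[I]^{-n}$ over the ideals $I$ prime to $\ff$ with $\sigma_I=\gamma$. For a finite extension $L/K$, Goss's zeta value $\zeta_{O_L}(n)$ is the sum of $[N_{L/K}\mathfrak I]^{-n}$ over the non-zero ideals $\mathfrak I$ of the integral closure $O_L$ of $A$ in $L$.

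\begin{corollary}\label{C:Goss}
Let $n\geq1$. Each value $\zeta(\gamma,n)$ with $\gamma\in G$, and each value $\zeta_{O_L}(n)$ with $K\subset L\subset E$, has a $p$-power in $\cZ_\ff[\pi_\rho]$.
\end{corollary}

\begin{proof}
Write $\gamma=\sigma_\fa^{-1}$. By \eqref{E:Hayes}, we have $\sigma_I=\gamma$ exactly when $I\fa=aA$ with $a$ monic and $a\equiv1\bmod\ff$. Hence
\[ \zeta(\gamma,n)=[\fa]^n\sum_{d\geq0}S_d(\fa,1;n), \]
and we apply Theorems \ref{T:converse} and \ref{T:main}.

Let $p^e$ be the largest power of $p$ dividing $[L:K]$. The Euler factors at the primes dividing $\ff$ lie in $k^\times$. Comparing the remaining Euler factors, as in \cite[Section 8.10]{Gos96}, we find
\[ \zeta_{O_L}(n)\in k^\times\prod_\chi\Big(\sum_{\gamma\in G}\chi(\gamma)\zeta(\gamma,n)\Big)^{p^e}, \]
where $\chi$ runs over the characters $\Gal(L/K)\to\overline{\mathbb F}_q^\times$. This proves the second assertion.
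\end{proof}

For $\ff=A$ we have $E=H$, and Corollary \ref{C:Goss} is Theorem C.

\begin{remark}\label{R:Q}
Theorem \ref{T:main} is false in general with $Q=1$. Take $\ff=A$, $q>2$, and let $X$ be an elliptic curve with class number at least $2$. By the proof of Theorem \ref{T:converse}, the values $\zeta(\gamma,1)$ are combinations of periods of extensions of $A(0)$ by $A(1)$. With $Q=1$ they would all lie in $k+k\pi_\rho+\cZ_{A,1}$, and $\cZ_{A,1}$ has dimension one. But Green and Ngo Dac \cite{GN20} proved that these values and $\pi_\rho$ are algebraically independent.
\end{remark}

\end{document}
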